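\documentclass[a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=red]{hyperref}

\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ln}[2]{\bigl\|#2\bigr\|_{L^{#1}_\Omega}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\title{On the optimal rate of propagation of chaos for Coulomb Brownian particles}
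\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For Brownian particles with 3D repulsive Coulomb interaction, Li and Liu recently proved propagation of chaos in path space, without a rate, for initial densities in $H^m$, $m>3/2$, with finite second moment. In this paper we determine the size of the error in every dimension $d\ge3$, assuming only that the initial density is bounded. The expected uniform distance on $[0,T]$, $T\ge1$, between a particle and its synchronously coupled McKean trajectory has the exact order $\sqrt{\log(2+T)/N}$ for $d=3$, $\sqrt{(\log N)/N}$ for $d=4$, and $N^{-1/(d-2)}$ for $d\ge5$, with constants independent of $N$ and $T$. We first establish pointwise bounds for the joint densities of the relative positions. An explicit two-particle corrector then removes the close encounters and allows us to close the coupling estimate.
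\end{abstract}

\section{Introduction}

Mean field theory describes a large system of weakly interacting particles by a single nonlinear equation. Its probabilistic form is propagation of chaos: particles that start independently stay asymptotically independent, and each of them follows a diffusion driven by its own law. The notion goes back to Kac \cite{kac} and McKean \cite{mckean}; see also Sznitman \cite{sznitman}. For Lipschitz forces, each trajectory stays within distance $O(N^{-1/2})$ of its limit on bounded time intervals. Our aim is to find the corresponding distance for the Coulomb force.

We study $N$ particles in $\R^d$, $d\ge3$, governed by
\begin{equation}\label{eq:particles}
 \dd X_i^N=b_i^N\,\dd t+\sqrt2\,\dd B_i,\qquad
 b_i^N=\frac1N\sum_{j\ne i}F(X_i^N-X_j^N),\qquad
 \mu_t^N=\frac1N\sum_i\delta_{X_i^N(t)}.
\end{equation}
The initial positions are iid with density $\rho_0$. The $B_i$ are standard Brownian motions, independent of each other and of the initial positions. The interaction is repulsive and has no cutoff:
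\begin{equation}\label{eq:kernel}
 g(x)=c_d|x|^{2-d},\qquad -\Delta g=\delta_0,\qquad F=-\nabla g .
\end{equation}
The limit is the McKean SDE
\begin{equation}\label{eq:mckean}
 \dd\bar X_i=b_t(\bar X_i)\,\dd t+\sqrt2\,\dd B_i,\qquad b_t=F*\rho_t,
\end{equation}
in which the density $\rho_t$ of $\bar X_i(t)$ solves
\begin{equation}\label{eq:fp}
 \partial_t\rho=\Delta\rho-\nabla\cdot(b\rho),\qquad \rho|_{t=0}=\rho_0 .
\end{equation}
We use the synchronous coupling: $\bar X_i(0)=X_i^N(0)$, and the same $B_i$ drives both processes. The law of the path $\bar X_i$ is denoted by $\mu$, and the empirical measure of the particle paths by $\mu^N$.

Most quantitative results for singular forces concern the law at a fixed time. They rest on the relative entropy method of Jabin and Wang \cite{JW}, the modulated energy of Serfaty \cite{serfaty}, and the modulated free energy of Bresch, Jabin and Wang \cite{BJW}. Rosenzweig and Serfaty \cite{RS} obtained global-in-time estimates on $\R^d$ for potentials less singular than the Coulomb one, and Chodron de Courcel, Rosenzweig and Serfaty \cite{CRS} obtained uniform-in-time estimates for periodic Riesz flows. Recently, Wang and Zhao \cite{WZ} and Delgadino, Gvalani and Rosenzweig \cite{DGR} reached the optimal order $N^{-1}$ for the modulated free energy, under regularity assumptions on the limit. They treat locally square integrable potentials, which include \eqref{eq:kernel} for $d=3$ but not for $d\ge4$. Estimates at fixed times do not by themselves control trajectories.

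Less is known in path space. Fournier, Hauray and Mischler \cite{FHM} treated the 2D viscous vortex model, and Liu and Yang \cite{LY} the 2D Coulomb system, both by compactness. Hao, R\"ockner and Zhang \cite{HRZ} proved convergence of trajectories for forces that are locally in $L^q$ with $q>d$, which excludes \eqref{eq:kernel}. Rates for trajectories are available when the Coulomb force is cut off at an $N$-dependent distance, as in the work of Lazarovici and Pickl \cite{LP} on the Vlasov--Poisson system.

The closest result is that of Li and Liu \cite{LL}, which builds on Li, Liu and Yu \cite{LLY}. For $d=3$ and $\rho_0\in H^m$, $m>3/2$, with finite entropy, second moment and energy, they prove that $\E\sup_{t\le T}|X_i^N-\bar X_i|\to0$ for each fixed $T$. They identify the time marginals by compactness, so no rate is obtained. They then estimate the time integral of the absolute value of the drift error. That quantity does not see the cancellation in time which produces the true rate.

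We obtain the sharp rate in three steps. First, we bound the joint densities of the relative positions pointwise, up to a stopping time. We use the $L^q$ estimates for the BBGKY hierarchy introduced by Bresch, Jabin and Soler \cite{BJS}. To go beyond short times we split the force and control its far part separately, as Jiang and Wu \cite{JWu} did for kinetic systems. To reach $q=\infty$ and all times we let $q$ vary, following Gross \cite{gross}. Second, we make a change of variables of Zvonkin type \cite{zvonkin}, built from an exact solution of the two-particle problem. It replaces $F$ by a force cut off near the interparticle distance. Third, we close the coupling for the cutoff force with a discrete version of Loeper's estimate \cite{loeper}. From \cite{LL} we borrow the idea of stopping at local concentration and the logarithmic virial identity.

To state the result, put
\begin{equation}\label{eq:rates}
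 \eps_N=\begin{cases}N^{-1/2},&d=3,\\ (N^{-1}\log N)^{1/2},&d=4,\\ N^{-1/(d-2)},&d\ge5,\end{cases}
 \qquad
 \Lambda_T=\begin{cases}\sqrt{\log(2+T)},&d=3,\\ 1,&d\ge4.\end{cases}
\end{equation}

\begin{theorem}\label{thm:main}
Let $d\ge3$, and let $\rho_0$ be a probability density with $\|\rho_0\|_\infty\le M$. There is $C=C(d,M)$ such that, for all $N\ge2$, $1\le i\le N$ and $T>0$,
\begin{equation}\label{eq:upper}
 \E\sup_{t\le T}|X_i^N(t)-\bar X_i(t)|\le C\Lambda_T\eps_N .
\end{equation}
Conversely, for each $T_*>0$ there are $c>0$ and $N_0$, depending on $d$, $\rho_0$ and $T_*$, such that for all $N\ge N_0$ and $T\ge T_*$,
\begin{equation}\label{eq:lower}
 \E\sup_{t\le T}|X_i^N(t)-\bar X_i(t)|\ge c\Lambda_T\eps_N .
\end{equation}
In particular, for fixed $T$ and $k$, the law of the first $k$ paths converges weakly to $\mu^{\otimes k}$, and $\mu^N\to\mu$ in probability in $\bfP(C([0,T];\R^d))$.
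\end{theorem}

Since $H^m(\R^3)\subset L^\infty$ for $m>3/2$, the theorem covers all the data of \cite{LL}. It shows that the coupling error is bounded uniformly in time exactly when $d\ge4$. The lower bound concerns the synchronous coupling; other couplings of the path laws might do better. Unbounded initial densities are not treated.

The rates have a simple explanation. The pair potential $g/N$ is comparable to the noise at a distance $\ell\sim N^{-1/(d-2)}$. Encounters at a distance $\varrho\ge\ell$ add a variance of order $\varrho^{4-d}/N$ to the displacement of a particle. The largest distances dominate for $d=3$, all dyadic distances contribute equally for $d=4$, and the distance $\ell$ dominates for $d\ge5$.

Section \ref{sec:density} proves the density bounds, and Section \ref{sec:close} removes the close encounters. The upper bound is proved in Section \ref{sec:path} and the lower bound in Section \ref{sec:lower}.

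\section{The density bounds for the relative positions}\label{sec:density}

We drop the superscript $N$ from $X_i^N$ and write
\[
 D_i=X_i-\bar X_i,\qquad Z_j=X_1-X_j,\qquad \bar Z_j=\bar X_1-\bar X_j,\qquad m(t)=(1+t)^{-d/2}.
\]
The empirical measure of the $\bar X_i(t)$ is $\bar\mu^N_t$. We write $\|\cdot\|_q$ for Lebesgue norms, $\|\cdot\|_{L^q_\Omega}$ for norms of random variables, and $q'$ for the conjugate exponent. The exponent $p$ always satisfies
\begin{equation}\label{eq:p}
 1<p<\frac d{d-1},
\end{equation}
so that $F\in L^p_{\mathrm{loc}}$. Until Section \ref{sec:lower}, the constants $C,c$ depend only on $d$, $M$ and $p$.

\subsection{Mean field decay and energy dissipation}

We will often use the following bound, obtained by splitting the integral at distance $\varrho$. If $f\le C\varrho^{-d}$ is a probability density and $0<a<d$, then
\begin{equation}\label{eq:split}
 \sup_x\int|x-y|^{-a}f(y)\,\dd y\le C_a\varrho^{-a}.
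\end{equation}

\begin{lemma}\label{lem:pde}
Equation \eqref{eq:fp} has a unique global mild solution that is bounded in $L^1\cap L^\infty$. It satisfies
\begin{gather}
 \|\rho_t\|_\infty+t^{1/2}\|\nabla\rho_t\|_\infty+t^{3/4}[\nabla\rho_t]_{C^{1/2}}\le Cm(t),\qquad
 \|b_t\|_\infty\le C(1+t)^{(1-d)/2},\label{eq:decay}\\
 \|\nabla(K*\rho_t)\|_\infty\le C(1+t^{-1/2})m(t)\qquad\text{if }\ |K(z)|+|z||\nabla K(z)|\le C|z|^{1-d}.\label{eq:lip}
\end{gather}
The SDE \eqref{eq:mckean} has a unique strong solution, whose transition density from time $s$ to time $t$ is at most $C(t-s)^{-d/2}$.
\end{lemma}

\begin{proof}
The map $f\mapsto F*f$ is bounded from $L^1\cap L^\infty$ to $L^\infty$. A contraction argument for Duhamel's formula gives a unique local solution, which is a probability density. Since $\nabla\cdot b=\rho\ge0$, the drift makes a nonpositive contribution to $\frac{\dd}{\dd t}\|f\|_q^q$ for every solution $f\ge0$ of $\partial_tf=\Delta f-\nabla\cdot(bf)$. Hence $\|\rho_t\|_\infty\le M$ and the solution is global. For the same reason, Nash's argument \cite{nash} gives $\|f_t\|_\infty\le C(t-s)^{-d/2}\|f_s\|_1$. This proves the bounds on $\|\rho_t\|_\infty$ and on the transition density, and \eqref{eq:split} gives the bound on $b$.

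On $[t/2,t]$, the coefficients of $\partial_t\rho-\Delta\rho+b\cdot\nabla\rho+\rho\cdot\rho=0$ satisfy $t^{1/2}|b|+t\rho\le C$. Interior parabolic estimates at scale $t^{1/2}$ complete the proof of \eqref{eq:decay}. For \eqref{eq:lip}, split $K$ smoothly at distance $\sqrt{1+t}$. Put the derivative on $\rho_t$ in the inner part and on $K$ in the outer part. Taking $K=F$, we see that $b$ has a Lipschitz constant that is integrable in time, so \eqref{eq:mckean} is well posed.
\end{proof}

For the particles, let $\cE_N(x)=\frac1{2N^2}\sum_{i\ne j}g(x_i-x_j)$. As $g$ is harmonic away from the origin, It\^o's formula gives the identity used in \cite{LY,LLY,LL}:
\begin{equation}\label{eq:energy}
 \cE_N(X(t))+\int_0^t\frac1N\sum_i|b_i^N|^2\,\dd s=\cE_N(X(0))+\cM^{\cE}(t),\qquad
 \dd\langle\cM^\cE\rangle=\frac2{N^2}\sum_i|b_i^N|^2\,\dd t.
\end{equation}
The left side is a nonnegative local martingale. Thus, from any configuration $x$ of distinct points, the system neither collides nor explodes, and it defines a strong Markov process with
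\begin{equation}\label{eq:diss}
 \E_x\int_0^\infty\frac1N\sum_i|b_i^N|^2\,\dd t\le\cE_N(x).
\end{equation}
In particular, It\^o's formula applies by localization to functions that are singular only at collisions. The same is true for the $\bar X_i$, which have bounded drift.

\subsection{The marginal bound before local concentration}

By \eqref{eq:split} and \eqref{eq:decay}, we can fix $\kappa=\kappa(d,M)$ such that
\begin{equation}\label{eq:kappa}
 \sup_x\int|x-y|^{1-d}\rho_t(y)\,\dd y\le\frac\kappa3(1+t)^{-3/4}\qquad(t\ge0).
\end{equation}
For $0<R\le1$, let $w_t(z)=(|z|^2+R^2(1+t))^{(1-d)/2}$ and
\begin{equation}\label{eq:tau}
 \tau=\inf\Bigl\{t\ge0:\ \max_i\frac1N\sum_{j\ne i}w_t(X_i-X_j)\ge\kappa(1+t)^{-3/4}\Bigr\}.
\end{equation}
This stopping time is symmetric in the particles. The key result of this section is the following.

\begin{theorem}\label{thm:marginal}
There are $R$ and $A$, depending only on $d$ and $M$, such that for all $t\ge0$, $1\le k\le N-1$ and measurable $\varphi\ge0$,
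\begin{equation}\label{eq:marginal}
 \E\bigl[\one_{\{t<\tau\}}\varphi(Z_2(t),\dots,Z_{k+1}(t))\bigr]\le(Am(t))^k\int_{\R^{dk}}\varphi\,\dd z .
\end{equation}
\end{theorem}

Working with relative positions is what makes moment assumptions unnecessary. We stop the process, instead of modifying its drift, in order to keep the sign of $\nabla\cdot F$.

\begin{proof}
Let $A\ge2\max(M,1)$ be a constant to be chosen, and take $R=A^{-2}$. In this proof $C$ does not depend on $A$.

\emph{Step 1: the hierarchy.}
Fix $T,\delta>0$ and work on $[0,T]$. Let $\tau'$ be the minimum of $\tau$ and the first time at which two particles are within distance $\delta$. Let $F_\delta$ be the convolution of $F$ with a smooth radial probability density supported in $B(0,\delta)$. Then $\nabla\cdot F_\delta\ge0$. By Newton's theorem, $|F_\delta|\le|F|$, and $F_\delta=F$ outside $B(0,\delta)$. Put $\tilde Z_1=0$ and $\tilde Z_j=Z_j+\xi_j$ for $j\ge2$. Here the $\xi_j$ are iid, independent of the particles, with a smooth density supported in $B(0,\delta')$. Let $f_k(t,z)$, $z=(z_2,\dots,z_{k+1})$, be the density of $(\tilde Z_2,\dots,\tilde Z_{k+1})$ on the event $\{t<\tau'\}$. Set $z_1=0$ and $f_N=0$. Note that $\|f_k(t)\|_1\le1$ and $f_k(0)\le M^k$.

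We have $|F|\le Cw_t+S_t$, where $S_t=|F|\one_{\{|z|\le R\sqrt{1+t}\}}$. The functions $F_\delta$ and $w_t$ are Lipschitz. So, for $\delta'$ small enough, $t<\tau'$ and $i\le k+1$,
\[
 |b_i^N-G_i(\tilde Z)|\le C(1+t)^{-3/4}+\frac1N\sum_{j>k+1}S_t(\tilde Z_j-\tilde Z_i),\qquad
 G_i(z):=\frac1N\sum_{j\le k+1,\,j\ne i}F_\delta(z_j-z_i).
\]
In the variables $z$, differentiation in $x_i$ is represented by $\nabla_1=\sum_{j\ge2}\nabla_{z_j}$ and by $\nabla_i=-\nabla_{z_i}$ for $i\ge2$. We have $\sum_i\nabla_i\cdot G_i\ge0$. Apply It\^o's formula to nonnegative test functions. Killing at $\tau'$ can only decrease their expectations, so
\begin{equation}\label{eq:bbgky}
 \partial_tf_k\le\sum_{i=1}^{k+1}\nabla_i\cdot(\nabla_if_k-G_if_k-\Phi_i),
\end{equation}
where $\Phi_i/f_k$ is the conditional expectation of $b_i^N-G_i$ given $t<\tau'$ and $(\tilde Z_2,\dots,\tilde Z_{k+1})=z$. By exchangeability,
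\[
 |\Phi_i|\le C(1+t)^{-3/4}f_k+\int S_t(y-z_i)f_{k+1}(t,z,y)\,\dd y .
\]
H\"older's inequality in $y$ then gives
\begin{equation}\label{eq:flux}
 \|\Phi_i\|_q\le C(1+t)^{-3/4}\|f_k\|_q+\|S_t\|_{q'}\|f_{k+1}\|_q .
\end{equation}
Thanks to the $\xi_j$, the right side of \eqref{eq:bbgky} is smooth in $z$, bounded in $L^1\cap L^\infty$ and right continuous in $t$. Thus \eqref{eq:bbgky} holds pointwise after integration in time, and $f_k$ has no upward jumps. The time derivatives below are upper right derivatives.

\emph{Step 2: a closed inequality.}
Define $\mathcal A(t)=m(t)^{-1}\max_k\|f_k(t)\|_\infty^{1/k}$. Suppose that $t_1=\inf\{t:\mathcal A(t)>A\}$ is less than $T$. Then $t_1>0$, $\mathcal A\le A$ on $[0,t_1)$, and $\mathcal A(t_1)\ge A$.

Let $q=q(s)\ge2d$ be smooth with $\dot q>0$, and put $a(s)=\max_k\|f_k(s)\|_{q(s)}^{1/k}$. For $s<t_1$, interpolation gives $a\le(Am(s))^{1/q'}$. Also $\|S_s\|_{q'}\le C(R\sqrt{1+s})^{1-d/q}$. Hence
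\[
 \|S_s\|_{q'}\,a(s)\le CR^{1/2}A(1+s)^{(1-d)/2}\le C(1+s)^{-3/4}.
\]
Let $k$ attain the maximum defining $a(s)$. Then $\|f_{k+1}\|_q\le a\|f_k\|_q$, so \eqref{eq:flux} gives $\|\Phi_i\|_q\le C(1+s)^{-3/4}\|f_k\|_q$.

Put $P=f_k^q/\|f_k\|_q^q$ and $I(P)=\int|\nabla P|^2/P$. Multiply \eqref{eq:bbgky} by $f_k^{q-1}$ and integrate. The terms with $G_i$ have a nonpositive sum. Young's inequality and $\sum_i|\nabla_if_k|^2\ge|\nabla_zf_k|^2$ yield
\[
 \frac{\dd}{\dd s}\log\|f_k\|_q\le\frac{\dot q}{q^2}\int P\log P-\frac{q-1}{2q^2}I(P)+Ckq(1+s)^{-3/2}.
\]
The logarithmic Sobolev inequality \cite{gross}, in its Euclidean form, states that
\[
 \int_{\R^n}P\log P\le\frac\sigma2I(P)-\frac n2\log(2\pi e^2\sigma)\qquad(\sigma>0)
\]
for every probability density $P$. With $n=dk$ and $\sigma=(q-1)/\dot q$, we obtain
\begin{equation}\label{eq:closed}
 \frac{\dd}{\dd s}\log a\le Cq(1+s)^{-3/2}+\frac d2\,\frac{\dot q}{q^2}\log\frac{\dot q}q .
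\end{equation}

\emph{Step 3: the choice of $q$.}
For $0<L\le t_1$ and $q_0\ge2d$, take $q(s)=q_0\sqrt{L/(t_1-s)}$ on $[t_1-L,t_1)$. Since $f_k$ has no upward jumps, $\|f_k(t_1)\|_\infty\le\liminf_{s\uparrow t_1}\|f_k(s)\|_{q(s)}$. Integration of \eqref{eq:closed} therefore gives
\[
 \log\bigl(m(t_1)\mathcal A(t_1)\bigr)\le\log a(t_1-L)+Cq_0L(1+t_1-L)^{-3/2}+\frac d{2q_0}\bigl(2-\log(2L)\bigr).
\]
If $t_1\le1$, take $L=t_1$ and $q_0=2d/t_1$. As $a(0)\le\max(M,1)$, we get $\mathcal A(t_1)\le C$. If $t_1>1$, take $L=t_1/2$ and $q_0=2d$. We get
\[
 m(t_1)\mathcal A(t_1)\le C\bigl(Am(t_1/2)\bigr)^{1-1/(2d)}t_1^{-1/4}\le CA^{1-1/(2d)}m(t_1).
\]
For $A$ large, both conclusions contradict $\mathcal A(t_1)\ge A$. Hence $\mathcal A\le A$ on $[0,T)$. Letting $\delta'\to0$, then $\delta\to0$ and $T\to\infty$, proves \eqref{eq:marginal}.
\end{proof}

From now on $R$ is fixed. Expanding the square, we deduce from \eqref{eq:marginal} that for $\varphi\ge0$,
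\begin{equation}\label{eq:second}
 \Ln2{\one_{\{t<\tau\}}\textstyle\sum_{j\ge2}\varphi(Z_j(t))}\le C\bigl(Nm(t)\|\varphi\|_1+(Nm(t))^{1/2}\|\varphi\|_2\bigr).
\end{equation}

\section{The correction of close encounters}\label{sec:close}

We introduce two lengths and a dyadic partition of time:
\[
 \ell=(c_d/N)^{1/(d-2)},\qquad r=(N^{-1}\log N)^{1/d},\qquad t_n=2^n-1,\qquad I_n=[t_n,t_{n+1})\quad(n\ge0).
\]
We assume that $N$ is large enough, depending on $d$, that $\ell\le r\le1$ and $\log N\ge2$. In every dimension,
\begin{equation}\label{eq:scales}
 \ell+r^2\le C\eps_N .
\end{equation}
On $I_n$ we have $m(t)\le m_n:=2^{-nd/2}$, and we cut off the force at distance $r_n=2^{2n/5}r$.

Let $v(z)=zg(z)/4$, so that $2\Delta v=-F$. Fix a smooth radial function $0\le\chi\le1$ with $\chi=1$ on $B(0,1)$ and $\chi=0$ outside $B(0,2)$. Put
\begin{equation}\label{eq:K}
 \chi_n(z)=\chi(z/r_n),\qquad K_n=-2\Delta\bigl((1-\chi_n)v\bigr),\qquad K^t=K_n\quad\text{for }t\in I_n .
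\end{equation}
The kernel $K_n$ is smooth, vanishes on $B(0,r_n)$ and equals $F$ outside $B(0,2r_n)$. Moreover,
\begin{equation}\label{eq:Kprop}
 K_n-F=2\Delta(\chi_nv),\qquad |\nabla^lK_n(z)|\le C(|z|+r_n)^{1-d-l}\quad(l=0,1,2).
\end{equation}

\begin{proposition}\label{pro:cutoff}
The process $\cR(t)=\int_0^t\frac1N\sum_{j\ge2}(F-K^s)(Z_j(s))\,\dd s$ satisfies
\[
 \Ln p{\textstyle\sup_{t\le\tau}|\cR(t)|}\le C\eps_N .
\]
\end{proposition}

\subsection{The two-particle corrector}

The difference of the positions of an isolated pair has the generator $\cL=2\Delta+\frac2NF\cdot\nabla$. We solve $\cL u=-F/N$ exactly. Put $\alpha=1/(d-2)$, $\theta=g(z)/N=(\ell/|z|)^{d-2}$, and
\begin{equation}\label{eq:u}
 \varphi(\theta)=\frac{\int_0^\infty e^{-y}y^\alpha(y+\theta)^\alpha\,\dd y}{\int_0^\infty e^{-y}y^{2\alpha}\,\dd y},\qquad
 u(z)=\frac z2\bigl(\varphi(\theta)-1\bigr).
\end{equation}
For $d=3$ this is simply $u=v/N$.

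\begin{lemma}\label{lem:corrector}
Let $\gamma(z)=\min\{(\ell/|z|)^{d-2},\ell/|z|\}$. For $z\ne0$,
\begin{gather}
 \cL u=-F/N,\qquad \cL|u|\le0,\qquad |u|/|z|+|\nabla u|\le C\gamma,\qquad |\nabla u|\ge c\min(\theta,1),\label{eq:u1}\\
 |u-v/N|/|z|+|\nabla(u-v/N)|\le C(\ell/|z|)^{d-1}.\label{eq:u2}
\end{gather}
\end{lemma}

\begin{proof}
Using $F/N=-\nabla\theta=(d-2)\theta z/|z|^2$ and $\Delta\theta=0$, we compute
\[
 \cL(z\varphi(\theta))=-2(d-2)\bigl[\theta\varphi''-(\theta+2\alpha)\varphi'+\alpha\varphi\bigr]\nabla\theta .
\]
By \eqref{eq:u}, the bracket is a multiple of $\int_0^\infty\partial_y[e^{-y}y^{\alpha+1}(y+\theta)^{\alpha-1}]\,\dd y=0$. Since $\cL z=2F/N$, we get $\cL u=-F/N$.

As $0<\alpha\le1$, the function $\varphi$ is strictly increasing and concave, with $\varphi(0)=1$ and $\varphi'(0)=1/2$. Hence
\[
 0\le\theta\varphi'\le\varphi-1\le\min(\theta/2,C\theta^\alpha),\qquad \varphi-1\ge c\min(\theta,1).
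\]
These give the upper bounds in \eqref{eq:u1}. They also give the lower bound, since the tangential derivatives of $u$ have size $|u|/|z|$. From $u=|u|z/|z|$ and $|u|\le|z|\theta/4$ we obtain
\[
 \cL|u|=\frac{2(d-1)|u|}{|z|^2}-\frac{|F|}N\le\Bigl(\frac{d-1}2-(d-2)\Bigr)\frac\theta{|z|}\le0 .
\]
Finally, $(y+\theta)^{\alpha-2}\le\theta^{\alpha-1}/y$ gives $|\varphi''|\le C\theta^{\alpha-1}$, and so $|\varphi'-1/2|\le C\theta^\alpha$. As $u-v/N=\frac z2(\varphi-1-\theta/2)$, this proves \eqref{eq:u2}.
\end{proof}

\subsection{The error of the cutoff}

\begin{proof}[Proof of Proposition \ref{pro:cutoff}]
We estimate the increment of $\cR$ on each $I_n$. All time integrals are stopped at $\tau$, and sums over $j$ run over $j\ge2$. Put
\[
 \gamma_n=\gamma\one_{\{|z|\le2r_n\}},\qquad \Gamma(t)=\one_{\{t<\tau\}}\sum_j\gamma_n(Z_j(t)),\qquad
 \eta_n=Nm_n\|\gamma_n\|_1+(Nm_n)^{1/2}\|\gamma_n\|_2 .
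\]
By \eqref{eq:second}, $\|\Gamma(t)\|_{L^2_\Omega}\le C\eta_n$ for $t\in I_n$. Direct integration gives
\begin{equation}\label{eq:gamma}
 N\|\gamma_n\|_1\le Cr_n^2,\qquad
 N\|\gamma_n\|_2^2\le C\ell^2+\frac CN\int_\ell^{2r_n}\varrho^{3-d}\,\dd\varrho\le C2^{2n/5}\eps_N^2 .
\end{equation}
Together with \eqref{eq:scales} and $m_n\le2^{-3n/2}$, this yields
\begin{equation}\label{eq:eta}
 2^{n/2}\eta_n\le C2^{-n/20}\eps_N .
\end{equation}

The drift of $Z_j$ is $\frac2NF(Z_j)+\beta_j$, where $\beta_j=\frac1N\sum_{k\ne1,j}[F(Z_k)-F(Z_k-Z_j)]$. For $h=\chi_nu$ or $h=\chi_n|u|$, It\^o's formula reads
\begin{equation}\label{eq:ito}
 \dd\sum_jh(Z_j)=\sum_j\cL h(Z_j)\,\dd t+\dd\cM_h+\dd\cT_h,
\end{equation}
where $\cM_h(t_n)=\cT_h(t_n)=0$ and
\[
 \dd\cM_h=\sqrt2\sum_j\nabla h(Z_j)\,\dd(B_1-B_j),\qquad \dd\cT_h=\sum_j\nabla h(Z_j)\beta_j\,\dd t .
\]
In both cases $|\nabla h|\le C\gamma_n$. Hence $\dd\langle\cM_h\rangle\le C\Gamma^2\dd t$, and Doob's inequality gives
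\begin{equation}\label{eq:mart}
 \Ln2{\textstyle\sup_{I_n}|\cM_h|}\le C2^{n/2}\eta_n .
\end{equation}

\emph{The three-particle term.}
Write $|F|\le C2^{-n}+S$ with $S=|F|\one_{\{|z|\le2^{n/2}\}}$. By \eqref{eq:p}, $m_n\|S\|_p^p\le C2^{-np}$. Fix $k\ge2$, and let $S_j=S(Z_k)$ for all $j$, or $S_j=S(Z_k-Z_j)$ for all $j$. In the next display the sums run over $j\ne1,k$, and $\Gamma'=\sum_j\gamma_n(Z_j)$. H\"older's inequality and $p\le2$ give
\[
 \Bigl(\sum_j\gamma_n(Z_j)S_j\Bigr)^p\le(\Gamma')^{p-1}\sum_j\gamma_n(Z_j)S_j^p
 \le\eta_n^{p-1}\Bigl(1+\frac{\Gamma'}{\eta_n}\Bigr)\sum_j\gamma_n(Z_j)S_j^p .
\]
Expand the right side and apply \eqref{eq:marginal} with two and three relative positions, integrating first in $z_k$. Its expectation on $\{t<\tau\}$ is at most $C\eta_n^pm_n\|S\|_p^p$. Averaging over $k$ and adding the bounded part of $F$, we find
\begin{equation}\label{eq:three}
 \Ln p{\one_{\{t<\tau\}}\,\dd\cT_h/\dd t}\le C2^{-n}\eta_n,\qquad
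 \Ln p{\textstyle\sup_{I_n}|\cT_h|}\le C\eta_n .
\end{equation}

\emph{The size of the corrector.}
Let $U=\sum_j(\chi_nu)(Z_j)$ and $V=\sum_j(\chi_n|u|)(Z_j)$. Then $|U|\le V\le Cr_n\Gamma$ before $\tau$. For $h=\chi_n|u|$, \eqref{eq:u1} and $r_n\ge\ell$ give $\cL h\le C\gamma_n/r_n$. So, for $t_n\le s\le t<t_{n+1}\wedge\tau$,
\[
 V(t)\le Cr_n\Gamma(s)+\frac C{r_n}\int_s^t\Gamma+2\sup_{I_n}|\cM_h+\cT_h| .
\]
If $t-t_n\le r_n^2$, take $s=t_n$. Otherwise, average over $s\in[t-r_n^2,t]$. The Cauchy--Schwarz inequality gives in both cases
\[
 V(t)\le Cr_n\Gamma(t_n)+C\Bigl(\int_{I_n}\Gamma^2\Bigr)^{1/2}+2\sup_{I_n}|\cM_h+\cT_h| .
\]
As $r_n\le2^{n/2}$, the supremum of $|U|$ over $I_n\cap[0,\tau)$ has $L^p_\Omega$ norm at most $C2^{n/2}\eta_n$.

\emph{The residual.}
By \eqref{eq:K} and \eqref{eq:u1}, $\cL(\chi_nu)=(K_n-F)/N+E_n$, where
\[
 E_n=4\nabla\chi_n\cdot\nabla(u-v/N)+2(u-v/N)\Delta\chi_n+\tfrac2N(F\cdot\nabla\chi_n)u .
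\]
Lemma \ref{lem:corrector} gives $|E_n|\le C\ell(Nr_n^d)^{-1}\one_{\{|z|\le2r_n\}}$. Since $Nr_n^d\ge2^{6n/5}$, \eqref{eq:second} implies
\begin{equation}\label{eq:res}
 \Ln2{\one_{\{t<\tau\}}\textstyle\sum_j|E_n(Z_j(t))|}\le C2^{-6n/5}\ell\qquad(t\in I_n).
\end{equation}

Now \eqref{eq:ito} with $h=\chi_nu$ becomes
\begin{equation}\label{eq:Rdec}
 \cR(t)-\cR(t_n)=U(t_n)-U(t)+\cM_h(t)+\cT_h(t)+\int_{t_n}^t\sum_jE_n(Z_j)\,\dd s .
\end{equation}
The supremum of the right side over $I_n\cap[0,\tau)$ has $L^p_\Omega$ norm at most $C(2^{n/2}\eta_n+2^{-n/5}\ell)$. By \eqref{eq:eta} and \eqref{eq:scales}, the sum over $n$ is at most $C\eps_N$.
\end{proof}

We record two consequences of the case $n=0$ for the lower bound. Let $T<1$. If $d=3$, then \eqref{eq:gamma} gives $\eta_0+\ell=o(\eps_N)$, so
\begin{equation}\label{eq:short3}
 \Ln p{\one_{\{T<\tau\}}\cR(T)}=o(\eps_N)\qquad(N\to\infty).
\end{equation}
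In any dimension, let $\cM(t)=\sqrt2\sum_{j\ge2}\int_0^{t\wedge\tau}\nabla(\chi_0u)(Z_j)\,\dd(B_1-B_j)$. Use \eqref{eq:mart}--\eqref{eq:Rdec}, together with $|U|\le Cr\Gamma$ at the times $0$ and $T$. This gives
\begin{equation}\label{eq:short4}
 \Ln2{\cM(T)}\le C\eps_N,\qquad
 \Ln p{\one_{\{T<\tau\}}(\cR(T)-\cM(T))}\le C(T+r)\eps_N .
\end{equation}

\section{The propagation of chaos in path space}\label{sec:path}

Let $\cG$ be the $\sigma$-field generated by $X_1(0)$ and $B_1$, and let $Y_j(t)=\int_0^tK^s(\bar Z_j)\,\dd s$. Given $\cG$, the processes $Y_j$, $j\ge2$, are iid. Subtracting \eqref{eq:mckean} from \eqref{eq:particles}, we obtain
\begin{equation}\label{eq:dec}
 D_1=\cR+\cC+\Xi+\cB,
\end{equation}
where
\begin{align*}
 \cC(t)&=\int_0^t\bigl[K^s*\mu_s^N(X_1)-K^s*\bar\mu_s^N(\bar X_1)\bigr]\,\dd s,\qquad
 \Xi(t)=\frac1N\sum_{j\ge2}\bigl(Y_j(t)-\E[Y_j(t)\mid\cG]\bigr),\\
 \cB(t)&=\frac{N-1}N\int_0^t(K^s-F)*\rho_s(\bar X_1)\,\dd s-\frac1N\int_0^tb_s(\bar X_1)\,\dd s .
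\end{align*}
We state the three lemmas that we need, deduce the upper bound, and then prove the lemmas.

\begin{lemma}\label{lem:iid}
For all $T>0$,
\begin{equation}\label{eq:iid}
 \Ln2{\textstyle\sup_{t\le T}|\Xi|}\le C\Lambda_T\eps_N,\qquad
 \Ln2{\textstyle\sup_{t\le T}|\cB|}\le C(r^{5/2}+\Lambda_T/N).
\end{equation}
For every stopping time $\vartheta\le T$,
\begin{equation}\label{eq:meandrift}
 \E\Bigl[\sup_{\vartheta\le t\le T}\Bigl|\int_\vartheta^tb_s(\bar X_1)\,\dd s\Bigr|^2\Bigm|\mathcal F_\vartheta\Bigr]\le C\Lambda_T^2 .
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:stab}
Let $\lambda(t)=(1+t^{-1/2})(1+t)^{-11/10}$. For $t>0$,
\[
 \Ln p{\one_{\{t<\tau\}}\,\dd\cC/\dd t}\le C\lambda(t)\Bigl(\Ln p{\one_{\{t<\tau\}}D_1(t)}+N^{-1}\Bigr).
\]
\end{lemma}

\begin{lemma}\label{lem:crude}
For all $N\ge2$, $T>0$ and every configuration $x$ of distinct points,
\[
 \frac1N\sum_i\E_x\sup_{t\le T}\Bigl|\int_0^tb_i^N\,\dd s\Bigr|\le C\Lambda_T(1+\cE_N(x)).
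\]
\end{lemma}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
By \eqref{eq:split}, $\E\cE_N(X(0))\le C$. So Lemma \ref{lem:crude} and \eqref{eq:meandrift} give \eqref{eq:upper} for bounded $N$, and we may assume that $N$ is large.

Let $y(T)=\|\sup_{t\le T\wedge\tau}|D_1(t)|\|_{L^p_\Omega}$. By \eqref{eq:dec}, Proposition \ref{pro:cutoff} and Lemmas \ref{lem:iid} and \ref{lem:stab}, $y(T)$ is finite and
\[
 y(T)\le C\Lambda_T\eps_N+C\int_0^T\lambda(t)y(t)\,\dd t .
\]
Since $\Lambda_T$ is nondecreasing and $\int_0^\infty\lambda(t)\Lambda_t\,\dd t<\infty$, Gr\"onwall's inequality yields
\begin{equation}\label{eq:stopped}
 y(T)\le C\Lambda_T\eps_N,\qquad \Ln p{\textstyle\sup_{t\le\tau}|\cC(t)|}\le C\eps_N .
\end{equation}

Next we show that stopping is unlikely. As $w_t\le R^{1-d}(1+t)^{-1}$, there is $T_0=T_0(d,M)$ such that $\tau<\infty$ implies $\tau\le T_0$. The functions $w_t$ are uniformly Lipschitz. Hence \eqref{eq:kappa} and \eqref{eq:tau} give, on $\{\tau<\infty\}$,
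\begin{equation}\label{eq:exit}
 c\le\frac1N\sum_j|D_j(\tau)|+\sup_{t\le T_0}\|w_t*\nu_t\|_\infty,\qquad \nu_t=\bar\mu_t^N-\rho_t .
\end{equation}
The function $w_t$ is a multiple of $\int_0^\infty a^{(d-3)/2}e^{-aR^2(1+t)}e^{-a|z|^2}\dd a$. Thus $0\le\hat w_t\le\hat w_0$ and $\int(1+|\xi|^2)\hat w_0\,\dd\xi<\infty$. It\^o's formula for $e^{\mathrm i\xi\cdot\bar X_j}$, independence and Doob's inequality give
\[
 \E\sup_{t\le T_0}|\hat\nu_t(\xi)|\le C(1+|\xi|^2)N^{-1/2}.
\]
By Fourier inversion, the last term in \eqref{eq:exit} has expectation at most $CN^{-1/2}$. With \eqref{eq:stopped} and exchangeability, we obtain
\begin{equation}\label{eq:rare}
 \bfP(\tau<\infty)\le C\eps_N .
\end{equation}

It remains to control the paths after $\tau$. By exchangeability, the strong Markov property, Lemma \ref{lem:crude} and \eqref{eq:meandrift},
\begin{equation}\label{eq:after}
 \E\sup_{t\le T}|D_1(t)|\le y(T)+C\Lambda_T\,\E\bigl[\one_{\{\tau<\infty\}}(1+\cE_N(X(\tau)))\bigr].
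\end{equation}
By \eqref{eq:energy},
\[
 \cE_N(X(\tau))\le C+|\cE_N(X(0))-\E\cE_N(X(0))|+\sup_t|\cM^\cE(t)| .
\]
The last term has expectation at most $CN^{-1/2}$, by \eqref{eq:diss} and Doob's inequality. For the middle term, write $g=g\wedge N+(g-N)_+$. The first part gives a $U$-statistic with variance at most
\[
 CN^{-1}\|g*\rho_0\|_\infty^2+CN^{-2}\,\E\bigl(g(Z_2(0))\wedge N\bigr)^2\le C/N .
\]
The second part has expectation at most $C\ell^2$. Together with \eqref{eq:rare}, these estimates bound the last expectation in \eqref{eq:after} by $C\eps_N$. This proves \eqref{eq:upper}.

The convergence of $k$ paths follows by summing over $i\le k$. The bounded Lipschitz distance from $\mu^N$ to the empirical measure of the iid paths $\bar X_i$ is at most $\frac1N\sum_i\sup_{t\le T}|D_i|$. So the law of large numbers gives $\mu^N\to\mu$ in probability.
\end{proof}

\subsection{The independent particles}

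\begin{proof}[Proof of Lemma \ref{lem:iid}]
Given $\cG$, the density of $\bar Z_j(t)$ is at most $Cm(t)$. For $h$ smooth away from the origin, we use It\^o's formula in the form
\begin{equation}\label{eq:itobar}
 -2\int_s^t\Delta h(\bar Z_j)=h(\bar Z_j(s))-h(\bar Z_j(t))+\int_s^t\nabla h(\bar Z_j)\bigl(b(\bar X_1)-b(\bar X_j)\bigr)
 +\sqrt2\int_s^t\nabla h(\bar Z_j)\,\dd(B_1-B_j).
\end{equation}

\emph{The mean field drift.}
For $d\ge4$, \eqref{eq:meandrift} follows from \eqref{eq:decay}. For $d=3$, let $\bar X_0$ be a further copy of the McKean process, independent of everything else. Then $b_s(\bar X_1)$ is the average of $F(\bar Z_0)$ over $\bar X_0$. By Jensen's inequality it suffices to estimate $\int_\vartheta^tF(\bar Z_0)$. Apply \eqref{eq:itobar} with $h=v$. We have $|v|\le C$ and $|\nabla v|=c/|z|$. By \eqref{eq:split}, the average of $|\bar Z_0(s)|^{-2}$ over $\bar X_0$ is at most $C/(1+s)$. So the drift term has conditional $L^2$ norm at most $C\int_0^\infty(1+s)^{-3/2}\dd s$, and the martingale has conditional second moment at most $C\log(2+T)$. Doob's inequality gives \eqref{eq:meandrift}.

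\emph{The term $\cB$.}
By \eqref{eq:Kprop}, $(K_n-F)*\rho_t=2\sum_l\partial_l(\chi_nv)*\partial_l\rho_t$. Each $\partial_l(\chi_nv)$ has integral zero, is supported in $B(0,2r_n)$ and is bounded by $C|z|^{2-d}$. Hence
\[
 \int_{I_n}\|(K_n-F)*\rho_t\|_\infty\,\dd t\le Cr_n^{5/2}\int_{I_n}t^{-3/4}m(t)\,\dd t\le C2^{-n/4}r^{5/2}.
\]
Summing over $n$ and using \eqref{eq:meandrift} proves the bound on $\cB$.

\emph{The term $\Xi$.}
Let $\sigma_j$ be independent random signs. By symmetrization conditionally on $\cG$, it suffices to estimate $\Xi'=\frac1N\sum_{j\ge2}\sigma_jY_j$. For deterministic integrable functions $y_j$,
\begin{equation}\label{eq:signs}
 \E\sup_{t\in I_n}\Bigl|\sum_j\sigma_j\int_{t_n}^ty_j\Bigr|^2\le4\sum_j\Bigl(\int_{I_n}|y_j|\Bigr)^2 .
\end{equation}
Indeed, let $s_j\in I_n$ be independent random times with densities proportional to $|y_j|$. Then $\int_{t_n}^ty_j$ is the mean of $\one_{\{s_j\le t\}}\frac{y_j(s_j)}{|y_j(s_j)|}\int_{I_n}|y_j|$. By Jensen's inequality we may freeze the $s_j$. After ordering them, \eqref{eq:signs} is Doob's inequality.

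Let $W=|z|^2+r^2$. Take $h=W^{(3-d)/2}$ if $d\ge4$, and $h=-\log W$ if $d=3$. Then
\[
 |K^t|\le CW^{(1-d)/2}\le-C\Delta h,\qquad |\nabla h|\le CW^{(2-d)/2}.
\]
As $h$ is a convex function of $\sqrt W$, we also have $h(z)-h(z')\le CW(z)^{(2-d)/2}|z-z'|$. The increment of $\bar Z_j$ over $I_n$ has conditional second moment at most $C2^n$. Therefore \eqref{eq:itobar} gives
\[
 \E\Bigl(\int_{I_n}|K_n(\bar Z_j)|\Bigr)^2\le C2^n\sup_{t\in I_n}\E W(\bar Z_j(t))^{2-d}
 \le C2^n\Bigl(m_n\int_{|z|\le2^{n/2}}W^{2-d}\,\dd z+2^{n(2-d)}\Bigr).
\]
The right side is at most $C$ if $d=3$, and at most $C2^{-n/2}N\eps_N^2$ if $d\ge4$. By \eqref{eq:signs},
\begin{equation}\label{eq:block}
 \Ln2{\textstyle\sup_{t\in I_n}|\Xi'(t)-\Xi'(t_n)|}\le
 \begin{cases}C\eps_N,&d=3,\\ C2^{-n/4}\eps_N,&d\ge4.\end{cases}
\end{equation}
For $d\ge4$, summing over $n$ finishes the proof.

Let $d=3$. By \eqref{eq:Kprop} and \eqref{eq:itobar} with $h=\chi_nv$,
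\[
 \Ln2{\textstyle\int_{I_n}(K_n-F)(\bar Z_j)}\le C(m_nr_n^3)^{1/2}+C(2^nm_nr_n)^{1/2}\le C2^{-n/20}.
\]
Combining this with \eqref{eq:itobar} for $h=v$, we obtain
\begin{equation}\label{eq:Ymart}
 \sup_n\Ln2{Y_j(t_n)-H_j(t_n)}\le C,\qquad
 H_j(t):=\sqrt2\int_0^t\nabla v(\bar Z_j)\,\dd(B_1-B_j),
\end{equation}
and $\E|H_j(T)|^2\le C\Lambda_T^2$. Put $H=\frac1N\sum_j\sigma_jH_j$. Orthogonality of the signs and Doob's inequality give
\[
 \E\sup_{t\le T}|H(t)|^2\le C\Lambda_T^2/N,\qquad \E|\Xi'(t_n)-H(t_n)|^2\le C/N .
\]
At most $C\Lambda_T^2$ intervals $I_n$ meet $[0,T]$. Bounding a maximum of squares by their sum, and using \eqref{eq:block}, we conclude that $\E\sup_{t\le T}|\Xi'|^2\le C\Lambda_T^2/N$.
\end{proof}

\subsection{The stability of the cutoff force}

A direct Lipschitz estimate for $K_n$ would put a factor $\log N$ into Gr\"onwall's inequality. The following discrete $L^p$ version of Loeper's estimate \cite{loeper} avoids it.

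\begin{lemma}\label{lem:loeper}
Let $\nu$ and $\bar\nu$ be the empirical measures of points $x_1,\dots,x_N$ and $\bar x_1,\dots,\bar x_N$. Suppose that both give mass at most $Lr_n^d$ to every ball of radius $r_n$. Then
\[
 \frac1N\sum_i|K_n*(\nu-\bar\nu)(x_i)|^p\le CL^p\,\frac1N\sum_j|x_j-\bar x_j|^p .
\]
\end{lemma}

\begin{proof}
Let $\phi$ be a fixed smooth radial probability density, rescaled to have support in $B(0,r_n)$. Then $\phi*\nu+\phi*\bar\nu\le CL$. Write $K_n=F*\phi*\phi+K'$. By Newton's theorem, $K'$ is supported in $B(0,2r_n)$. Since $|\nabla K'|\le Cr_n^{-d}$,
\[
 |K'(x_i-x_j)-K'(x_i-\bar x_j)|\le Cr_n^{-d}\bigl(\one_{\{|x_i-x_j|\le2r_n\}}+\one_{\{|x_i-\bar x_j|\le2r_n\}}\bigr)|x_j-\bar x_j| .
\]
The matrix multiplying $|x_j-\bar x_j|$ has row and column sums at most $CNL$. Schur's test gives the desired bound for $K'$.

For the other part we argue by duality. Let $\xi_i\in\R^d$ satisfy $\frac1N\sum_i|\xi_i|^{p'}\le1$. Put $J=\frac1N\sum_i\xi_i\phi(\cdot-x_i)$ and $\Psi(y)=\int J(x)\cdot F(x-y)\,\dd x$. H\"older's inequality gives $\|J\|_{p'}\le CL^{1/p}$. Let $\Psi^*$ be the Hardy--Littlewood maximal function of $|\nabla\Psi|$. The Calder\'on--Zygmund and maximal inequalities give $\|\Psi^*\|_{p'}\le CL^{1/p}$. We also have the pointwise inequality $|\Psi(y)-\Psi(y')|\le C|y-y'|(\Psi^*(y)+\Psi^*(y'))$; see \cite{hajlasz}. Hence
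\begin{align*}
 \frac1N\sum_i\xi_i\cdot F*\phi*\phi*(\nu-\bar\nu)(x_i)
 &=\frac1N\sum_j\bigl[\phi*\Psi(x_j)-\phi*\Psi(\bar x_j)\bigr]\\
 &\le\frac CN\sum_j|x_j-\bar x_j|\bigl[\phi*\Psi^*(x_j)+\phi*\Psi^*(\bar x_j)\bigr].
\end{align*}
By H\"older's inequality, this is at most $C(\frac1N\sum_j|x_j-\bar x_j|^p)^{1/p}L^{1/p'}\|\Psi^*\|_{p'}$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stab}]
Fix $t\in I_n$. Put $\lambda_0=(1+t)^{-11/10}$ and $\bar N=N(2+t)$. Then $m(t)\le\lambda_0$, and our choice of $r_n$ gives
\begin{equation}\label{eq:many}
 Nr_n^d\lambda_0\ge c\log\bar N .
\end{equation}
We have $|\dd\cC/\dd t|\le2\|K_n\|_\infty\le CN$. So an event of probability $C\bar N^{-4}$ contributes at most $C\lambda(t)/N$ to the norm, and may be discarded. Write
\begin{equation}\label{eq:twoterms}
 \dd\cC/\dd t=K_n*(\mu_t^N-\bar\mu_t^N)(X_1)+\bigl[K_n*\bar\mu_t^N(X_1)-K_n*\bar\mu_t^N(\bar X_1)\bigr].
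\end{equation}

Let $k=\lceil A_1Nr_n^d\lambda_0\rceil$ with $A_1$ a large constant. If a ball of radius $r_n$ contains more than $k$ particles, then some particle has $k$ others within distance $2r_n$. By \eqref{eq:marginal} and \eqref{eq:many}, the probability that this happens and $t<\tau$ is at most
\[
 N\binom{N-1}k\bigl(Cm(t)r_n^d\bigr)^k\le N(C/A_1)^k\le\bar N^{-4}.
\]
The same bound holds for the independent particles. Outside these two symmetric events, Lemma \ref{lem:loeper} applies with $L=C\lambda_0$. By exchangeability, it gives the required bound for the first term in \eqref{eq:twoterms}.

For the second term, condition on $\cG$ and fix $x$. The variables $\nabla K_n(x-\bar X_j)$, $j\ge2$, are iid. They are bounded by $Cr_n^{-d}$ and have variance at most $Cm(t)r_n^{-d}$. By \eqref{eq:lip}, their mean is at most $C\lambda(t)$. The term $j=1$ contributes at most $C/(Nr_n^d)\le C\lambda_0$ to $\nabla K_n*\bar\mu^N_t(x)$. For large $A_2$, Bernstein's inequality gives
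\[
 \bfP\bigl(|\nabla K_n*\bar\mu_t^N(x)|>A_2\lambda(t)\bigm|\cG\bigr)\le C\exp(-cA_2Nr_n^d\lambda_0).
\]
Apply this on a net of mesh $\bar N^{-2}$ in the ball $B(\bar X_1,\bar N^2)$. The net has at most $C\bar N^{4d}$ points, and $\|\nabla^2K_n\|_\infty\le CN^2$. By \eqref{eq:many}, outside an event of probability $C\bar N^{-4}$ we have $|\nabla K_n*\bar\mu_t^N|\le C\lambda(t)$ on the whole ball. The second term in \eqref{eq:twoterms} is then at most $C\lambda(t)|D_1|$ if $|D_1|\le\bar N^2$. If $|D_1|>\bar N^2$, the same bound follows from $\|K_n\|_\infty\le CN$.
\end{proof}

\subsection{The displacement from an arbitrary configuration}

\begin{proof}[Proof of Lemma \ref{lem:crude}]
Write $Z_{ij}=X_i-X_j$ and $b_i=b_i^N$.

\emph{The case $d=3$.}
We use the logarithmic virial identity of \cite{LL}, without a cutoff. The drift of $\log|Z_{ij}|$ is
\[
 2|Z_{ij}|^{-2}+|Z_{ij}|^{-2}Z_{ij}\cdot(b_i-b_j)\ge|Z_{ij}|^{-2}-|b_i-b_j|^2 .
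\]
Let $e_{ij}=\E_x\int_0^\infty|b_i-b_j|^2\dd t$. Then $\E_x\sup_{t\le T}|Z_{ij}(t)-Z_{ij}(0)|\le C\sqrt{T(1+e_{ij})}$. We also have $\log(|z|/|z'|)\le\log(1+|z-z'|)+1/|z'|$. By localization and Jensen's inequality,
\[
 \E_x\int_0^T|Z_{ij}|^{-2}\dd t\le C\bigl(\Lambda_T^2+e_{ij}+|x_i-x_j|^{-1}\bigr).
\]
Next apply It\^o's formula to the bounded function $v(Z_{ij})$, for which $2\Delta v=-F$ and $|\nabla v|=c/|z|$. The Cauchy--Schwarz and Doob inequalities give
\[
 \E_x\sup_{t\le T}\Bigl|\int_0^tF(Z_{ij})\Bigr|\le C+C(1+e_{ij})^{1/2}\Bigl(\E_x\int_0^T|Z_{ij}|^{-2}\Bigr)^{1/2}
 \le C\Lambda_T\bigl(1+e_{ij}+|x_i-x_j|^{-1}\bigr).
\]
Averaging over $i\ne j$ and using \eqref{eq:diss} proves the claim.

\emph{The case $d\ge4$.}
Put
\[
 \psi_i=\frac1N\sum_{j\ne i}|Z_{ij}|^{3-d},\qquad P_i=\frac1N\sum_{j\ne i}|Z_{ij}|^{1-d},\qquad
 \Theta(y)=1-(1+y)^{-2/(d-3)}.
\]
Since $\Delta|z|^{3-d}=-(d-3)|z|^{1-d}$, Young's inequality and the concavity of $\Theta$ bound the drift of $\Theta(\psi_i)$ from above by
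\[
 -\Theta'(\psi_i)P_i+C\Theta'(\psi_i)\psi_i|b_i|^2+\frac CN\sum_{j\ne i}\Theta'(\psi_i)|Z_{ij}|^{3-d}|b_j|^2 .
\]
Here $\Theta'(y)y\le C$. For the last term, fix $j$ and list the other indices as $i_1,i_2,\dots$ in order of decreasing distance from $X_j$. Let $a_l=N^{-1}|Z_{i_lj}|^{3-d}$. For $l'<l$ we have $|Z_{i_li_{l'}}|\le2|Z_{i_{l'}j}|$, and so $\psi_{i_l}\ge2^{3-d}(a_1+\dots+a_l)$. As $\Theta'$ is decreasing,
\[
 \frac1N\sum_{i\ne j}\Theta'(\psi_i)|Z_{ij}|^{3-d}\le\int_0^\infty\Theta'(2^{3-d}y)\,\dd y=2^{d-3}.
\]
Since $0\le\Theta\le1$, summation over $i$ and \eqref{eq:diss} give
\[
 \E_x\int_0^\infty\frac1N\sum_i\Theta'(\psi_i)P_i\,\dd t\le C(1+\cE_N(x)).
\]
It remains to check that $|b_i|\le C\Theta'(\psi_i)P_i+|b_i|^2$. If $\psi_i\le1$, this follows from $|b_i|\le CP_i$. If $\psi_i>1$, Jensen's inequality gives $P_i\ge\psi_i^{(d-1)/(d-3)}$. Then $\Theta'(\psi_i)P_i\ge c$, and we use $|b_i|\le1+|b_i|^2$.
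\end{proof}

\section{The optimality of the rates}\label{sec:lower}

In this section the constants may also depend on $\rho_0$. Conditionally on $\cG$, the Marcinkiewicz--Zygmund inequality $\E|\sum_j\xi_j|\ge c\,\E(\sum_j|\xi_j|^2)^{1/2}$ applies to the independent centered summands of $\Xi$. With the Cauchy--Schwarz inequality, it gives
\begin{equation}\label{eq:MZ}
 \E|\Xi(t)|\ge cN^{-1/2}\,\E\bigl|Y_2(t)-\E[Y_2(t)\mid\cG]\bigr|\ge cN^{-1/2}\,\E|Y_2(t)-Y_3(t)| .
\end{equation}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
We first prove that
\begin{equation}\label{eq:liminf}
 \liminf_{N\to\infty}\eps_N^{-1}\,\E\sup_{t\le T_*}|D_1(t)|>0 .
\end{equation}
We may assume $T_*<1$. Suppose that \eqref{eq:liminf} fails, and restrict $N$ to a subsequence along which the quantity tends to zero. Estimate \eqref{eq:stopped} also holds for an exponent larger than $p$, so interpolation gives $y(T_*)=o(\eps_N)$. By Lemmas \ref{lem:iid} and \ref{lem:stab}, the terms $\cB$ and $\cC$ are then also $o(\eps_N)$ up to time $T_*\wedge\tau$. Thus \eqref{eq:dec} gives, for every fixed $T\le T_*$,
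\begin{equation}\label{eq:cancel}
 \Ln p{\one_{\{T<\tau\}}(\cR(T)+\Xi(T))}=o(\eps_N).
\end{equation}

\emph{Step 1: $d=3$.}
By \eqref{eq:cancel}, \eqref{eq:short3}, \eqref{eq:iid} and \eqref{eq:rare}, we have $\E|\Xi(T)|=o(N^{-1/2})$. Also $Y_j(T)\to\int_0^TF(\bar Z_j)$ in $L^1_\Omega$. So \eqref{eq:MZ} gives $\int_0^TF(\bar Z_2)=\int_0^TF(\bar Z_3)$ almost surely, for every $T\le T_*$. Differentiating at $T=0$ and using the injectivity of $F$, we get $X_2(0)=X_3(0)$ almost surely. This is impossible.

\emph{Step 2: $d\ge4$.}
In this step $c$ and $C$ are independent of $T$, and $N\to\infty$ with $T$ fixed. Apply \eqref{eq:itobar} with $h=\bar v:=(1-\chi_0)v$. For $t\le1$,
\[
 \E|\bar v(\bar Z_j)|^2\le C+C\int_r^1\varrho^{5-d}\dd\varrho=o(N\eps_N^2),\qquad
 \E|\nabla\bar v(\bar Z_j)|^2\le C+C\int_r^1\varrho^{3-d}\dd\varrho\le CN\eps_N^2 .
\]
Center each term of \eqref{eq:itobar} conditionally on $\cG$ and sum over $j$. This gives $\|\Xi(T)-\bar\cM(T)\|_{L^2_\Omega}\le CT\eps_N+o(\eps_N)$ and $\|\bar\cM(T)\|_{L^2_\Omega}\le C\eps_N$, where
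\[
 \bar\cM(t)=\frac{\sqrt2}N\sum_{j\ge2}\int_0^t\Bigl[\bigl(\nabla\bar v(\bar Z_j)-\nabla\bar v*\rho_s(\bar X_1)\bigr)\dd B_1-\nabla\bar v(\bar Z_j)\,\dd B_j\Bigr].
\]
Let $\cN(t)=\cM(t)+\bar\cM(t\wedge\tau)$. By \eqref{eq:cancel}, \eqref{eq:short4} and \eqref{eq:rare},
\begin{equation}\label{eq:Nsmall}
 \Ln p{\cN(T)}\le CT\eps_N+o(\eps_N).
\end{equation}

We now bound the quadratic variation of $\cN$ from below. Define
\[
 \zeta=(g/N)^2\one_{\{\eps_N\le|z|\le r/2\}},\qquad q_j=\int_0^T\zeta(\bar Z_j)\,\dd t,\qquad Q=\sum_{j\ge2}q_j .
\]
Let $\Omega_i=\{\tau\le T\}\cup\{\sup_{t\le T}|D_i|>\eps_N/4\}$, and let $Q'=\sum_{j\ge2}q_j\one_{(\Omega_1\cup\Omega_j)^c}$. Before $\tau$, the coefficient of $\dd B_j$ in $\cN$ is
\[
 -\sqrt2\bigl[\nabla(\chi_0u)(Z_j)+N^{-1}\nabla\bar v(\bar Z_j)\bigr].
\]
Outside $\Omega_1\cup\Omega_j$, whenever $\zeta(\bar Z_j)>0$, we have $\nabla\bar v(\bar Z_j)=0$ and $|Z_j|\le\frac32|\bar Z_j|<r$. By \eqref{eq:u1} and $\ell\le C\eps_N$, the square of the coefficient is then at least $c\zeta(\bar Z_j)$. Hence the trace of $\langle\cN\rangle_T$ is at least $cQ'$.

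For large $N$, direct integration gives $c\eps_N^2\le N\|\zeta\|_1\le C\eps_N^2$. The density of $\bar Z_j(t)$ equals $\|\rho_t\|_2^2$ at the origin, and its Lipschitz constant is at most $Ct^{-1/2}$. For $t\le1$, $\rho_t$ has mass at least $1/2$ in a fixed ball, so $\|\rho_t\|_2\ge c$. Thus $\E Q\ge cT\eps_N^2$ for large $N$.

For the second moment, note that $\E[q_j\mid\cG]\le CT\eps_N^2/N$. Also $\zeta\le C(\eps_N/|z|)^{2(d-2)}\one_{\{|z|\ge\eps_N\}}$, so $\|\zeta\|_\infty\le C$ and $\|\zeta\|_{3/2}\le C\eps_N^{2d/3}$. The Markov property and the bound on the transition density give
\[
 \E q_j^2\le C\,\E q_j\int_0^\infty\min\{1,(\eps_N^2/t)^{d/3}\}\,\dd t\le C\eps_N^2\,\E q_j .
\]
By conditional independence, $\E Q^2\le CT\eps_N^4$.

By our assumption and \eqref{eq:rare}, $\bfP(\Omega_1)\to0$. Exchanging the labels $1$ and $j$ leaves $q_j$ unchanged, so $\E(Q-Q')\le2\E[Q\one_{\Omega_1}]=o(\eps_N^2)$. The Burkholder--Davis--Gundy, Doob and H\"older inequalities now give, for large $N$,
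\[
 \E|\cN(T)|^p\ge c\,\E(Q')^{p/2}\ge c\,\frac{(\E Q')^{2-p/2}}{(\E Q^2)^{1-p/2}}\ge cT\eps_N^p .
\]
Comparison with \eqref{eq:Nsmall} yields $cT^{1/p}\le CT$, which is false for small $T$. This proves \eqref{eq:liminf}. Since the left side of \eqref{eq:lower} is nondecreasing in $T$, it also proves \eqref{eq:lower} for $d\ge4$.

\emph{Step 3: the growth in time for $d=3$.}
By \eqref{eq:dec}, Proposition \ref{pro:cutoff}, \eqref{eq:iid}, \eqref{eq:stopped} and \eqref{eq:rare}, for $n\ge2$,
\[
 \E|D_1(t_n)|\ge\E|\Xi(t_n)|-CN^{-1/2}-C\sqrt n\,N^{-3/4}.
\]
Put $H'=H_2(t_n)-H_3(t_n)$. By \eqref{eq:MZ} and \eqref{eq:Ymart}, $\E|\Xi(t_n)|\ge cN^{-1/2}(\E|H'|-C)$.

Choose $R_1$ such that $\bfP(|\bar Z_2(0)|\le R_1)\ge1/2$. Conditionally on this event, the mean of $\int_1^{t_n}t^{-2}|\bar Z_2|^2\dd t$ is at most $Cn$. The Cauchy--Schwarz inequality gives
\[
 (\log t_n)^2\le\int_1^{t_n}|\bar Z_2|^{-2}\dd t\int_1^{t_n}t^{-2}|\bar Z_2|^2\dd t .
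\]
So $\int_0^{t_n}|\bar Z_2|^{-2}\dd t\ge cn$ with probability at least $1/4$. The $\dd B_2$ part of $H_2-H_3$ has quadratic variation $c\int|\bar Z_2|^{-2}\dd t$. The Burkholder--Davis--Gundy and Doob inequalities therefore give $\|H'\|_{L^{3/2}_\Omega}\ge c\sqrt n$. As $\|H'\|_{L^2_\Omega}\le C\sqrt n$, interpolation yields $\E|H'|\ge c\sqrt n$.

It follows that there are $n_0$ and $N_0$ such that $\E|D_1(t_n)|\ge c\sqrt{n/N}$ for all $n\ge n_0$ and $N\ge N_0$. This is \eqref{eq:lower} for $T\ge t_{n_0}$. For $T_*\le T\le t_{n_0}$, it follows from \eqref{eq:liminf}.
\end{proof}

\end{document}
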